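\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\br}[1]{\left\langle #1\right\rangle}

\title{The exact de Almeida--Thouless line of the Viana--Bray and Bethe lattice spin glasses of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

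\begin{document}
\maketitle

\begin{abstract}
We study Ising spin glasses with bounded symmetric couplings and a uniform external field $h>0$ on sparse Erd\H os--R\'enyi graphs and on random regular graphs. The cavity method predicts that the replica-symmetric formula for the free energy is exact precisely when the leading eigenvalue $\lambda$ of an explicit integral operator satisfies
$$\lambda\le1.$$
We prove this prediction for every sufficiently large fixed degree, uniformly when the rescaled inverse temperature and the field range over a compact subset of $(0,\infty)^2$. The critical case $\lambda=1$ is included, and beyond it the error of the formula is $O((\lambda-1)^3)$. We also show, for every degree, that the formula fails when $\lambda>1$.

The proof starts from the scheme of Kusuoka and Nakajima [arXiv:2608.23413] for the Sherrington--Kirkpatrick model, in which a two-replica bound localizes the overlap and a cavity expansion improves the localization. We carry the expansion one order further and determine the sign of its cubic term. The M\'ezard--Parisi formula is not used.
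\end{abstract}

\section{Introduction}

\subsection{Model and main results}

We treat two ensembles of random graphs on $[N]=\{1,\dots,N\}$. In the \emph{regular ensemble}, each vertex has $d$ half-edges, where $d\ge3$ is an integer. In the \emph{Poisson ensemble}, the numbers of half-edges are independent Poisson variables with mean $d>0$. List the $L$ half-edges in uniformly random order, and let $v_1,\dots,v_L$ be their vertices.

Let $J$ be a bounded symmetric random variable which is not identically zero, and let $J_1,J_2,\dots$ be independent copies. The inverse temperature is absorbed in $J$. For $h>0$ and $\sigma\in\Sigma_N\coloneqq\{-1,1\}^N$, set
\[
H_N(\sigma)\coloneqq\sum_{k\le L/2}J_k\sigma_{v_{2k-1}}\sigma_{v_{2k}}+h\sum_{i=1}^N\sigma_i,
\qquad
\phi_N\coloneqq\frac1N\E\log\sum_{\sigma\in\Sigma_N}e^{H_N(\sigma)}.
\]
The Poisson ensemble gives the Viana--Bray model, and the regular ensemble gives the Bethe lattice spin glass. Put
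\begin{equation}\label{eq:param}
\theta\coloneqq\tanh J,\qquad \beta\coloneqq(d\,\E\theta^2)^{1/2},\qquad \eta\coloneqq\|\theta\|_\infty<1 .
\end{equation}
Let $D_r\coloneqq d-r$ in the regular ensemble, and let $D_r$ be Poisson with mean $d$ in the Poisson ensemble. With $d_r\coloneqq\E D_r$, both ensembles satisfy
\begin{equation}\label{eq:bias}
\E[D_r\,\psi(D_r-1)]=d_r\,\E\psi(D_{r+1}).
\end{equation}

Given a probability measure $\pi$ on $[-1,1]$, let $x,x_1,x_2,\dots$ have law $\pi$ and let $\theta_1,\theta_2,\dots$ be copies of $\theta$, all independent. Define
\begin{equation}\label{eq:y}
y_r\coloneqq\tanh\Big(h+\sum_{i\le D_r}\artanh(\theta_ix_i)\Big).
\end{equation}
We call $\pi$ a \emph{replica-symmetric fixed point} if $y_1$ has law $\pi$. Its free energy is
\begin{equation}\label{eq:RS}
\phi^{\RS}\coloneqq\frac d2\E\log\cosh J+\E\log\sum_{\eps=\pm1}e^{h\eps}\prod_{i\le D_0}(1+\theta_ix_i\eps)-\frac d2\E\log(1+\theta x_1x_2).
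\end{equation}
Its stability is governed by the operator
\begin{equation}\label{eq:K}
(\sK\varphi)(z)\coloneqq d_1\,\E\left[\frac{\theta^2(1-y_2^2)^2}{(1+\theta zy_2)^4}\,
\varphi\Big(\frac{y_2+\theta z}{1+\theta zy_2}\Big)\right]
\end{equation}
through the number
\begin{equation}\label{eq:lambda}
\lambda\coloneqq\limsup_{n\to\infty}\Big(\int\sK^n1\dd\pi\Big)^{1/n}.
\end{equation}
On the limiting tree, $\int\sK^n1\dd\pi$ is the expected sum of the squared responses of the root magnetization to the cavity magnetizations in generation $n$. Thus $\lambda=1$ is the point at which the spin-glass susceptibility of the tree diverges. In the setting of the following theorem, $\lambda$ is the leading eigenvalue of $\sK$ (Lemma~\ref{lem:eigen}).

\begin{theorem}\label{thm:main}
Let $\cK\subset(0,\infty)^2$ be compact. There are $\eta_\cK>0$ and $C_\cK<\infty$ with the following property in both ensembles. If $(\beta,h)\in\cK$ and $\eta\le\eta_\cK$, then the replica-symmetric fixed point is unique, and
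\begin{equation}\label{eq:main1}
\lim_{N\to\infty}\phi_N=\phi^{\RS}\qquad\text{if and only if}\qquad\lambda\le1 .
\end{equation}
Moreover,
\begin{equation}\label{eq:main2}
\limsup_{N\to\infty}|\phi^{\RS}-\phi_N|\le C_\cK(\lambda-1)_+^3 .
\end{equation}
\end{theorem}

For example, the theorem applies to $J=\pm\beta_0/\sqrt d$ for all $(\beta_0,h)$ in a given compact subset of $(0,\infty)^2$, once $d$ is large enough. The degree stays fixed as $N\to\infty$, and the criterion $\lambda\le1$ carries no error term in $d$.

One direction of \eqref{eq:main1} needs no assumption on the degree or on the temperature.

\begin{theorem}\label{thm:unstable}
In both ensembles, for all $d$, $J$ and $h$ as above, every replica-symmetric fixed point with $\lambda>1$ satisfies
\[
\limsup_{N\to\infty}\phi_N<\phi^{\RS}.
\]
\end{theorem}

We do not prove the converse of Theorem~\ref{thm:unstable} for small degrees, and we do not treat unbounded couplings.

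\subsection{Background and previous research}

For the Sherrington--Kirkpatrick (SK) model, de Almeida and Thouless \cite{AT} computed the line on which the replica-symmetric solution loses stability. Toninelli \cite{Toninelli} proved that the replica-symmetric formula fails on the unstable side. Its validity on the whole stable side was proved only recently, by Lopatto \cite{Lopatto}. Kusuoka and Nakajima \cite{KN} then gave a second proof, with optimal $O(N^{-1})$ bounds in the interior of the stable region.

Viana and Bray \cite{VB} introduced the diluted model, in which a spin has boundedly many neighbours on average. Thouless \cite{Thouless} located the instability in a field on the tree, and Carlson, Chayes, Chayes, Sethna and Thouless \cite{CCCST} analysed the tree recursion near the zero-field critical point. M\'ezard and Parisi \cite{MP} developed the theory of symmetry breaking on random graphs. The line $\lambda=1$ has been computed numerically and is used in physics as the phase boundary \cite{PPR,JKK,PRR}. Equation (9) of Parisi, Ricci-Tersenghi and Rizzo \cite{PRR} is the adjoint eigenvalue equation of \eqref{eq:K} at $\lambda=1$, written in terms of cavity fields. See \cite{DNR} for a recent expansion at large degree by the methods of physics.

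On the rigorous side, interpolation shows that the replica-symmetric and symmetry-breaking formulas are upper bounds \cite{FL,FLT,PT,LO}. At zero field the fixed point $\delta_0$ is explicit and $\phi^{\RS}$ is the annealed free energy. Guerra and Toninelli \cite{GT} proved the formula for the zero-field Viana--Bray model up to its critical line. Exact thresholds are also known for large classes of models with an explicit uniform fixed point \cite{CEJKK}.

In a field, the fixed point is not explicit and the annealed free energy is not the right one. The replica-symmetric formula was proved by Talagrand \cite[Chapter~6]{Talagrand} under a contraction condition. Biswas, Chen and Sen \cite{BCS} enlarged the range to
\[
d\,\min\big\{1,\ 6e^{4h}\,\E[|J|e^{4|J|}]\big\}\le1 .
\]
For $J=\pm\beta_0/\sqrt d$ this requires $\beta_0=O(d^{-1/2})$, whereas the transition occurs at $\beta_0$ of order one. The comparison with the SK model in \cite{GT,DMS} determines the free energy up to an error that vanishes as $d\to\infty$, so it does not give an exact formula at a fixed degree. The M\'ezard--Parisi formula has recently been proved for diluted even $p$-spin models \cite{OpenAI,PanMP}. It is an infimum over hierarchies of arbitrary depth, and it does not by itself say where the infimum is replica symmetric. To our knowledge, Theorem~\ref{thm:main} is the first exact determination of this phase boundary in a nonzero uniform field at finite degree.

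\subsection{Outline of the proof: from Gaussian coercivity to an exact threshold}

The argument of \cite{KN}, which builds on Talagrand's methods \cite{Talagrand}, has two steps. The two-replica Guerra--Talagrand bound excludes fixed deviations of the overlap along a smart path. A cavity expansion then bounds the second moment of the deviation by its third moment, up to $O(N^{-1})$, and the first step allows the third moment to be absorbed.

The first step concerns free energies and tolerates small errors. It therefore passes from the SK model to diluted models of large degree. The second step can be carried out in the diluted model itself, around the exact fixed point $\pi$. The expansion involves infinitely many multi-overlaps, but we show that the ordinary overlap controls all of them. We test the expansion against the eigenfunction of $\sK$, so that the linear term at time $s$ of the path is exactly $s\lambda$.

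Absorbing the cubic term would now give replica symmetry only when $1-\lambda$ exceeds a constant times the radius of localization. At fixed degree this radius is positive. To reach $\lambda=1$ we compute the cubic term. If $X_{ab}$ denotes the centered limiting overlap, the result is
\[
(1-s\lambda)\,\E X_{12}^2\approx-s^2\beta^4\big(2w_1\E X_{12}X_{13}X_{23}-w_2\E X_{12}^3\big),
\]
with an error that is a small multiple of $\E|X_{12}|^3$. The ratio $w_2/w_1$ is known in physics as the parameter exponent \cite{PRR}. Ultrametricity and the Ghirlanda--Guerra identities show that the bracket is at least $\min\{w_2,w_1-w_2\}\E|X_{12}|^3$. We check that $0<w_2<w_1$ on the de Almeida--Thouless line. Hence $s\lambda\le1$ forces $X_{12}=0$.

\subsection{Organization of the paper}

Section~\ref{sec:coer} contains the estimates on the fixed point and the coercivity bound. Section~\ref{sec:conc} introduces the diluted smart path and localizes the overlap. Section~\ref{sec:cavity} develops the cavity expansion. Theorems~\ref{thm:main} and~\ref{thm:unstable} are proved in Sections~\ref{sec:concl} and~\ref{sec:unstable}. Two finite-volume statements are proved in Appendix~\ref{app}.

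In Sections~\ref{sec:coer}--\ref{sec:concl}, $(\beta,h)\in\cK$ and $\eta$ is small. Constants $c,C>0$ depend only on $\cK$. We write $o_\cK(1)$ for a quantity that tends to zero as $\eta\to0$, uniformly over $(\beta,h)\in\cK$, the law of $J$ and the choice of fixed point. The symbol $o_N(1)$, and $O(\cdot)$ applied to a function of $N$, refer to $N\to\infty$ with the model fixed.

\section{The replica-symmetric solution and coercivity}\label{sec:coer}

\subsection{Estimates on the Gaussian fixed point}

Let $Z$ be a standard Gaussian variable. Let $q$ be the unique solution of $q=\E\tanh^2(h+\beta\sqrt q\,Z)$; see \cite[Proposition~1.3.8]{Talagrand}. It is positive and, by uniqueness, continuous in $(\beta,h)$. Put $Y\coloneqq h+\beta\sqrt q\,Z$ and
\begin{align*}
\alpha&\coloneqq\beta^2\E\sech^4Y,&
\kappa&\coloneqq\E[1-4\tanh^2Y+3\tanh^4Y],\\
w_1&\coloneqq\E\sech^6Y,&
w_2&\coloneqq2\E[\tanh^2Y\sech^4Y].
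\end{align*}
We use the Markov semigroup
\[
(\sT_t\varphi)(z)\coloneqq\frac{e^{-t/2}}{\cosh z}\,\E\big[(\varphi\cosh)(z+\sqrt t\,Z)\big].
\]
Its generator is $\frac12\partial^2+\tanh\cdot\,\partial$. Hence $\sT_t\tanh=\tanh$ and $\partial_t\sT_t\tanh^2=\sT_t\sech^4$.

\begin{lemma}\label{lem:gauss}
Let $\beta,h>0$.
\begin{enumerate}
\item[(i)] $\beta^2\kappa<1$.
\item[(ii)] If $\alpha\le1$, then $\beta^2\E(\sT_t\sech^4)(Y)<1$ for all $t>0$.
\item[(iii)] If $\alpha=1$, then $0<w_2\le\frac23w_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the computation behind the Lata{\l}a--Guerra uniqueness lemma. Gaussian integration by parts gives $\beta^2q\kappa=\E[(Y-h)\tanh Y\sech^2Y]$. Since $h>0$, we have $\E[\tanh Y\sech^2Y]>0$. Also $z\tanh z\sech^2z\le\tanh^2z$. Therefore $\beta^2q\kappa<q$.

For the other parts we use the following result of Lopatto \cite[Section~5]{Lopatto}: if $\beta^2(1-q)>1$, then
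\begin{equation}\label{eq:Lop}
h<\beta^2q\qquad\text{and}\qquad\E(\sT_t\sech^4)(Y)\le e^{-t/2}\,\E\sech^4Y .
\end{equation}
(The proof given there applies to all $t\geq0$; we only use $t\le\beta^2(1-q)$.)

(ii) If $\beta^2(1-q)>1$, use \eqref{eq:Lop}. Otherwise, Jensen's inequality gives
$\sT_t\sech^4<1-\sT_t\tanh^2\le\sech^2$, and $\beta^2\E\sech^2Y=\beta^2(1-q)\le1$.

(iii) Here $\beta^2(1-q)>\alpha=1$, so $h<\beta^2q$. The even part of the density of $Y$ is $w(z)\cosh z$, where $w(z)$ is proportional to
\[
e^{-z^2/(2\beta^2q)}\,\frac{\cosh(hz/(\beta^2q))}{\cosh z}.
\]
Both $w$ and $\sech^3$ are even and decreasing on $[0,\infty)$. Since $(\sech^3)''=\sech^3(12\tanh^2-3)$,
\[
6w_2-3\E\sech^4Y=\int w\,(\sech^3)''=-\int w'\,(\sech^3)'\le0 .
\]
Now substitute $\E\sech^4Y=w_1+w_2/2$.
\end{proof}

\subsection{The diluted fixed point and the leading eigenfunction}

Write $\vartheta_j\coloneqq\E\theta^j$ and $q_j\coloneqq\int z^j\,\pi(\mathrm dz)$. By symmetry and \eqref{eq:param},
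\begin{equation}\label{eq:moments}
\vartheta_j=0\ \ (j\text{ odd}),\qquad d\vartheta_2=\beta^2,\qquad 0\le d\vartheta_j\le\beta^2\eta^{j-2}\ \ (j\ge2),\qquad \frac1d\le\frac{\eta^2}{\beta^2}.
\end{equation}
In particular $d_r/d=1+O(\eta^2)$ for $r\le4$.

\begin{lemma}\label{lem:clt}
A replica-symmetric fixed point exists. Every fixed point satisfies $\E y_r^j=\E\tanh^jY+o_\cK(1)$ for $r\le3$ and $j\le6$. In particular $q_2=q+o_\cK(1)$.
\end{lemma}

\begin{proof}
The map from $\pi$ to the law of $y_1$ is weakly continuous, so Schauder's theorem gives a fixed point. The summands in \eqref{eq:y} are symmetric and bounded by $2\eta$, and $d$ times their variance is $\beta^2q_2+O(\eta^2)$. Also $D_r/d\to1$ in probability as $\eta\to0$. The central limit theorem gives
\[
\E y_r^j=\E\tanh^j(h+\beta\sqrt{q_2}\,Z)+o_\cK(1).
\]
For $r=1$ and $j=2$ the left side is $q_2$. Compactness and the uniqueness of $q$ give $q_2=q+o_\cK(1)$, and the claim follows.
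\end{proof}

From now on $\pi$ is any fixed point. Uniqueness is proved in Section~\ref{subsec:end}.

\begin{lemma}\label{lem:eigen}
We have $\lambda=\alpha+o_\cK(1)$. For small $\eta$ there is a real even power series $\varphi(z)=\sum_k\varphi_kz^k$ such that
\[
\sK\varphi=\lambda\varphi,\qquad\varphi_0=1,\qquad|\varphi_k|\le C\eta\,16^{-k}\quad(k\ge1).
\]
\end{lemma}

\begin{proof}
We work in the space of functions that are continuous on $\{|z|\le16\}$ and holomorphic inside, with the supremum norm. On this disc, the argument of $\varphi$ in \eqref{eq:K} is $y_2+O(\eta)$. By Cauchy's estimate, $\|\sK-\sK_0\|\le C\eta$, where $\sK_0\varphi$ is the constant function $d_1\vartheta_2\E[(1-y_2^2)^2\varphi(y_2)]$.

The operator $\sK_0$ has rank one and norm at most $C$. Its nonzero eigenvalue $\alpha_0$ has eigenfunction $1$, and $\alpha_0=\alpha+o_\cK(1)\ge c$ by Lemma~\ref{lem:clt}. Its resolvent is bounded by $C$ on the circle of radius $\alpha_0/2$ around $\alpha_0$. Hence the Riesz projection of $\sK$ for this circle has rank one and is within $C\eta$ of that of $\sK_0$. Applying it to $1$ gives a real eigenfunction $1+O(\eta)$ with eigenvalue $\alpha_0+O(\eta)$.

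Normalize $\varphi(0)=1$. Cauchy's estimate gives the bounds on $\varphi_k$. Every function in the range of $\sK$ is even, because $\theta$ is symmetric. Finally, $\sK$ preserves positivity on $[-1,1]$, where $\frac12\le\varphi\le2$. So the eigenvalue equals \eqref{eq:lambda}.
\end{proof}

\subsection{Two-replica coercivity up to the critical line}

For $s\in[0,1]$, let $\br\cdot_s^{\SK}$ be the Gibbs expectation of the Gaussian smart path
\[
H^{\SK}_{N,s}(\sigma)\coloneqq\frac{\beta\sqrt s}{\sqrt{2N}}\sum_{i,j}g_{ij}\sigma_i\sigma_j+\sum_i\big(h+\beta\sqrt{(1-s)q}\,g_i\big)\sigma_i ,
\]
where the $g_{ij}$ and $g_i$ are independent standard Gaussians. Let $\phi_N^{\SK}(s)$ be its expected free energy per spin. Let $Z^{(2)}_{N,s}(v)$ be its two-replica partition function restricted to $\bar R_{12}=v$, where $\bar R_{12}\coloneqq N^{-1}\sum_i\sigma_i^1\sigma_i^2$. Put
\[
P_s\coloneqq\log2+\E\log\cosh Y+\frac{s\beta^2}4(1-q)^2 .
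\]

We state the Guerra--Talagrand bound in the form we need. Let $\iota=1$ for $v\ge0$ and $\iota=-1$ for $v<0$. Let $(Y_1,Y_2)$ be a Gaussian pair whose marginals have the law of $Y$ and whose covariance is $\beta^2((1-s)q+s\iota\min\{|v|,q\})$. Put $t\coloneqq s\beta^2(|v|-q)_+$, $Y_1'\coloneqq Y_1+\sqrt t\,Z'$ and $Y_2'\coloneqq Y_2+\iota\sqrt t\,Z'$, with an independent standard Gaussian $Z'$. Define
\[
G_s(\mu,v)\coloneqq2\E\log\E_{Z'}\sqrt{\cosh\mu\cosh Y_1'\cosh Y_2'+\sinh\mu\sinh Y_1'\sinh Y_2'}-2\E\log\cosh Y-t-\mu v .
\]
Then, for all $\beta,h>0$, all $\mu\in\mathbb R$ and every attainable $v$,
\begin{equation}\label{eq:GT}
\frac1N\E\log Z^{(2)}_{N,s}(v)\le2P_s+G_s(\mu,v).
\end{equation}
This is \cite[Lemma~A.2]{KN} with its recursion written out. The level with parameter $1$ in that recursion only adds the constant $s\beta^2(1-\max\{q,|v|\})$.

The next proof follows \cite[Section~2]{KN}, where $\alpha<1$ is assumed. We need a neighbourhood of the closed region.

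\begin{proposition}\label{prop:coer}
For every $\delta\in(0,1)$ there are $\epsilon,c_\delta>0$ such that, if $(\beta,h)\in\cK$, $\alpha\le1+\epsilon$ and $s\in[0,1]$, then
\[
\limsup_{N\to\infty}\frac1N\E\log\br{\1\{|\bar R_{12}-q|\ge\delta\}}_s^{\SK}\le-c_\delta .
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:gap}
\min_{|\mu|\le1}G_s(\mu,v)<0\qquad\text{if }\alpha\le1\text{ and }v\ne q .
\end{equation}
If $s=0$, then $G_0(0,v)=0$ and $\partial_\mu G_0(0,v)=q-v\ne0$. So let $s>0$. Note that $Y_1+Y_2\ne0$ almost surely, because $h>0$.

If $v<-q$, the functions $\cosh Y_1'$ and $\cosh Y_2'$ of $Z'$ are therefore not proportional. The strict Cauchy--Schwarz inequality gives $G_s(0,v)<0$.

If $v\ge-q$, then $G_s(0,v)=0$ and $\partial_\mu G_s(0,v)=g(v)-v$, where
\[
g(v)=\E[\tanh Y_1\tanh Y_2]\quad(|v|\le q),\qquad g(v)=\E(\sT_t\tanh^2)(Y)\quad(v\ge q).
\]
We have $g(q)=q$. For $|v|<q$, Gaussian differentiation gives
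\[
g'(v)=s\beta^2\E[\sech^2Y_1\sech^2Y_2]<s\alpha\le1,
\]
where the inequality is strict because $|Y_1|\ne|Y_2|$ almost surely. For $v>q$, Lemma~\ref{lem:gauss}(ii) gives $g'(v)=s\beta^2\E(\sT_t\sech^4)(Y)<1$. Thus $g(v)\ne v$ for $v\ne q$, which proves \eqref{eq:gap}.

The minimum in \eqref{eq:gap} is continuous in $(\beta,h,s,v)$. By compactness, for suitable $\epsilon,c_\delta>0$ it is at most $-3c_\delta$ whenever $\alpha\le1+\epsilon$ and $|v-q|\ge\delta$. There are $N+1$ attainable values of $v$, and each $\log Z^{(2)}_{N,s}(v)$ is $C\sqrt N$-Lipschitz in the Gaussian variables. Gaussian concentration and \eqref{eq:GT} give
\[
\frac1N\E\log\sum_{|v-q|\ge\delta}Z^{(2)}_{N,s}(v)\le2P_s-3c_\delta+o_N(1).
\]

The function $P_s-\phi_N^{\SK}(s)$ has derivative $\frac{\beta^2}4\E\br{(\bar R_{12}-q)^2}^{\SK}_s\ge0$, so it is at most $P_1-\phi_N^{\SK}(1)$. The limit of the latter is continuous in $(\beta,h)$, and it vanishes when $\alpha\le1$ by \cite[Theorem~1.1]{Lopatto}. After decreasing $\epsilon$, it is at most $c_\delta$ when $\alpha\le1+\epsilon$. Subtracting $2\phi_N^{\SK}(s)$ from the last display completes the proof.
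\end{proof}

\section{Preliminary concentration along a diluted smart path}\label{sec:conc}

\subsection{The path and its sum rule}

The path is the interpolation of Franz and Leone \cite{FL}, with some half-edges kept free as in \cite{LO,CP}. Extend the list $v_1,\dots,v_L$ by independent uniform vertices. In the Poisson ensemble, the extended list is an i.i.d.\ uniform sequence.

Put $M\coloneqq2\lfloor N^{2/3}\rfloor$ and $\Lambda\coloneqq dN-N^{3/4}$. Let $A$ and $B$ be independent Poisson variables with means $s\Lambda/2$ and $(1-s)\Lambda$. The positions of the list are used as follows.
\begin{itemize}
\item The first $M$ positions are \emph{marked}.
\item The next $2A$ positions are paired consecutively. A pair with vertices $v,v'$ carries an \emph{edge} factor $1+\theta\sigma_v\sigma_{v'}$.
\item Each of the next $B$ positions, with vertex $v$, carries a \emph{field} factor $1+\theta x\sigma_v$.
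\item The remaining positions are \emph{unused}.
\end{itemize}
Each factor has its own copies of $\theta$ and $x\sim\pi$. Outside an event of superpolynomially small probability, $M+2A+B\le L-\sqrt N$.

For replicas $\sigma^1,\sigma^2,\dots$ and a finite set $S$ of labels, define the multi-overlaps on the marked positions by
\[
R_S\coloneqq\frac1M\sum_{i\le M}\prod_{a\in S}\sigma^a_{v_i},\qquad Q_S\coloneqq R_S-q_{|S|}.
\]
Thus $Q_\varnothing=0$. We write $R_{ab}$ and $Q_{ab}$ when $S=\{a,b\}$.

We add two perturbations. The first is the factor $e^{g_N(\sigma)}$, where $g_N$ is a centered Gaussian field with covariance
\[
N^{3/5}\sum_{p\ge1}4^{-p}\gamma_p^2R_{12}^p,\qquad\gamma_p\in[0,3].
\]
The second, in the spirit of \cite{PanSpin}, provides stochastic stability. For $k,l\ge0$, let
\[
w_{k,l}(\sigma,\eps)\coloneqq e^{h\eps}\prod_{i\le k}(1+\theta_i\eps\sigma_{u_i})\prod_{k<i\le k+l}(1+\theta_i\eps x_i),\qquad
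W_{k,l}(\sigma)\coloneqq\sum_{\eps=\pm1}w_{k,l}(\sigma,\eps),
\]
where the $u_i$ are the vertices at independent uniform marked positions. For each $(k,l)$ we insert a Poisson number, with mean $2^{-k-l}\log N$, of independent copies of $W_{k,l}$.

The weight of $\sigma$ is $e^{h\sum_i\sigma_i}$ times the product of all these factors. Let $Z_{N,s}$ and $\br\cdot_s$ be the partition function and the Gibbs expectation. The perturbations change $\E\log Z_{N,s}$ by $O(N^{3/5})$, and the same holds for restricted two-replica partition functions. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:basic}
Fix $s$. The following statements hold uniformly in $(\gamma_p)$.
\begin{enumerate}
\item[(a)] $\E|\log Z_{N,s}-\E\log Z_{N,s}|=O(\sqrt N)$. The same holds for $\log\br{\1_{\mathcal S}}_s$, for any nonempty deterministic $\mathcal S\subset\Sigma_N^2$.
\item[(b)] Let $F$ be a continuous function of $\bar R_{12}$, of finitely many $R_S$, and of the spins of finitely many replicas at $k$ positions. Up to $o_N(1)$, the value of $\E\br F_s$ is the same whether these are the first $k$ unused positions or $k$ independent uniform marked positions. This extends to expectations of continuous functions of finitely many such averages $\br F_s$.
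\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:sumrule}
For any choice of $(\gamma_p)$ that does not depend on $s$,
\begin{equation}\label{eq:sumrule}
\phi^{\RS}-\phi_N=\frac d2\sum_{j\ge2}\frac{\vartheta_j}j\int_0^1\E\br{Q_{[j]}^2}_s\dd s+o_N(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_N(s)\coloneqq N^{-1}\E\log Z_{N,s}$, and let $v,v'$ be the vertices at the first two unused positions. Differentiating the Poisson weights and using the exchangeability of the list, we get
\[
\Phi_N'(s)=\frac d2\E\log\br{1+\theta\sigma_v\sigma_{v'}}_s-d\,\E\log\br{1+\theta x\sigma_v}_s+o_N(1).
\]
For $|z|\le1$ we have $\E\log(1+\theta z)=-\sum_{j\ge2}\vartheta_jz^j/j$. By Lemma~\ref{lem:basic}(b),
\begin{align*}
\Phi_N'(s)&=-\frac d2\sum_{j\ge2}\frac{\vartheta_j}j\E\br{R_{[j]}^2-2q_jR_{[j]}}_s+o_N(1)\\
&=-\frac d2\E\log(1+\theta x_1x_2)-\frac d2\sum_{j\ge2}\frac{\vartheta_j}j\E\br{Q_{[j]}^2}_s+o_N(1).
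\end{align*}
The errors are bounded, so we may integrate over $s$. Up to the perturbations and an expected number $O(N^{3/4})$ of factors, the system at $s=1$ is the original model, and the system at $s=0$ has a field on every half-edge. Hence $\Phi_N(1)=\phi_N-\frac d2\E\log\cosh J+o_N(1)$, and $\Phi_N(0)$ converges to the middle term of \eqref{eq:RS}.
\end{proof}

We now choose $(\gamma_p)$. For a monomial $f$ in $(R_{ab})_{a<b\le n}$ and $p\ge1$, let
\begin{equation}\label{eq:GGerr}
\Delta_N(s;f,n,p)\coloneqq\Big|n\E\br{fR_{1,n+1}^p}_s-\E\br f_s\,\E\br{R_{12}^p}_s-\sum_{b=2}^n\E\br{fR_{1b}^p}_s\Big| .
\end{equation}
By \cite[Theorem~3.2]{PanBook}, the average of \eqref{eq:GGerr} over independent uniform $\gamma_p\in[1,2]$ tends to zero, provided that the squared strength of the Gaussian perturbation diverges and dominates $\sup_\gamma\E|\log Z_{N,s}-\E\log Z_{N,s}|$. Here the squared strength is $N^{3/5}$, so Lemma~\ref{lem:basic}(a) verifies the hypothesis. There are countably many triples $(f,n,p)$. We can therefore fix deterministic $\gamma_p=\gamma_p(N)\in[1,2]$ such that
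\begin{equation}\label{eq:GGint}
\int_0^1\Delta_N(s;f,n,p)\dd s\longrightarrow0\qquad\text{for all }f,n,p .
\end{equation}

\subsection{Comparison with the Gaussian path}

The next lemma is a two-replica version of the large-degree comparisons in \cite{GT,DMS}.

\begin{lemma}\label{lem:univ}
For $s\in[0,1]$ and any nonempty deterministic $\mathcal S\subset\Sigma_N^2$,
\[
\frac1N\Big|\E\log\br{\1_{\mathcal S}}_s-\E\log\br{\1_{\mathcal S}}_s^{\SK}\Big|\le o_\cK(1)+o_N(1).
\]
\end{lemma}

\begin{proof}
Remove the perturbations. Up to constants that cancel in $\br{\1_{\mathcal S}}_s$, the factors are $e^{J\sigma_v\sigma_{v'}}$ and $e^{U\sigma_v}$, where $U=\artanh(\theta x)$. Let $F$ be the logarithm of the two-replica partition function restricted to $\mathcal S$, viewed as a function of the random coefficients of $\sigma_i\sigma_j$, $(i,j)\in[N]^2$, and of $\sigma_i$. Its first four derivatives in each coefficient are bounded by an absolute constant. It suffices to compare $\E F$ in the two models, since $\mathcal S=\Sigma_N^2$ is allowed.

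In the Poisson ensemble, the coefficients are independent symmetric compound Poisson variables. Replacing one with jump measure $\varrho$ by a centered Gaussian of variance $V$ changes $\E F$ by at most
\[
C\Big|\int z^2\dd\varrho-V\Big|+C\int z^4\dd\varrho .
\]
To see this, differentiate along the sum of a compound Poisson variable with jump measure $u\varrho$ and a Gaussian with variance $(1-u)V$, and apply Taylor's formula. We have
\[
d\,\E J^2=\beta^2+O(\eta^2),\qquad d\,\E U^2=\beta^2q_2+O(\eta^2),\qquad d\,\E U^4\le d\,\E J^4\le C\eta^2 .
\]
The total error is thus at most $CN(\eta^2+|q_2-q|+o_N(1))$, and Lemma~\ref{lem:clt} applies.

For the regular ensemble, start from $dN$ independent uniform vertices. For each vertex that occurs more than $d$ times, erase a uniformly chosen set of surplus occurrences. Fill the gaps with the missing occurrences in random order. The new list is exchangeable and has the correct counts, so it has the regular law. The expected number of changes is at most $N\sqrt d$. Adding or deleting a factor with an independent symmetric coefficient changes $\E F$ by at most $C\E J^2\le C/d$. So the two ensembles differ by at most $CN/\sqrt d\le C\eta N$.
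\end{proof}

\subsection{Exclusion of fixed deviations}

\begin{proposition}\label{prop:local}
For every $\delta\in(0,1)$ there is $\epsilon>0$ such that, if $(\beta,h)\in\cK$, $\alpha\le1+\epsilon$ and $\eta\le\epsilon$, then
\[
\lim_{N\to\infty}\E\br{\1\{|Q_{12}|>\delta\}}_s=0\qquad\text{for every }s\in[0,1].
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:coer} with $\delta/2$, then Lemmas~\ref{lem:univ} and~\ref{lem:basic}(a). For small $\epsilon$, the Gibbs probability of $|\bar R_{12}-q|\ge\delta/2$ is exponentially small with probability tending to one.

It remains to compare $\bar R_{12}$ with $R_{12}$. We claim that, for continuous $f=f(R_{12},\bar R_{12})\ge0$,
\begin{equation}\label{eq:marks}
\big|\E\br{f\,(\bar R_{12}-R_{12})}_s\big|\le C\eta\,\E\br f_s+o_N(1).
\end{equation}
Let $v$ be the vertex at the first unused position. Lemma~\ref{lem:basic}(b) gives $\E\br{fR_{12}}_s=\E\br{f\sigma_v^1\sigma_v^2}_s+o_N(1)$. In the Poisson ensemble, $v$ is uniform and independent of the Gibbs measure, so \eqref{eq:marks} follows.

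In the regular ensemble, $\bar R_{12}$ is the average of $\sigma^1_{v_i}\sigma^2_{v_i}$ over $i\le dN$, and all but $o(N)$ of these positions carry an edge or a field. Use exchangeability and the identity $\E[A\psi(A)]=\E A\cdot\E\psi(A+1)$, together with its analogue for $B$. Up to $o_N(1)$, they show that $\E\br{f\bar R_{12}}_s$ is the expectation of $f\sigma_v^1\sigma_v^2$ after one more factor has been placed at the first unused position. This factor is an edge with probability $s$ and a field otherwise. It changes the two-replica Gibbs measure by a density $1+O(\eta)$, which proves \eqref{eq:marks}.

Taking $f=(\pm(\bar R_{12}-R_{12})-C\eta)_+$ in \eqref{eq:marks} shows that $\E\br{f^2}_s\to0$. Since $C\eta+|q_2-q|<\delta/2$ for small $\eta$, the proposition follows.
\end{proof}

\section{Cavity expansions}\label{sec:cavity}

\subsection{The limiting cavity equations}

Consider arrays $R=(R_S)$ with entries in $[-1,1]$, together with signs $\eps=(\eps_a)_{a\ge1}$. Write $\eps_S\coloneqq\prod_{a\in S}\eps_a$. For a continuous function $f$ of the coordinates with labels in $[n]$, define
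\begin{equation}\label{eq:D}
\cD f\coloneqq\sum_{S\subset[n]}\sum_{m\ge0}\binom{-n}m\vartheta_{|T|}\,f\,\eps_TQ_T,\qquad T\coloneqq S\cup\{n+1,\dots,n+m\}.
\end{equation}
We iterate $\cD$ term by term, regarding each term as a function of $n+m$ replicas.

A \emph{cavity structure} with parameter $s$ is a family $(\nu_{k,l})_{k,l\ge0}$ of laws of $(R,\eps)$, invariant under finite permutations of the labels, with the five properties below. For $u\in[0,1]$ we write
\[
\nu_u^{(r)}\coloneqq\E\,\nu_{K,D_r-K},\qquad\text{where }K\text{ is binomial with parameters }(D_r,u).
\]
\begin{enumerate}
\item[(C1)] The law $\nu$ of $R$ under $\nu_{k,l}$ does not depend on $(k,l)$.
\item[(C2)] Under $\nu_{0,l}$, the signs are independent of $R$. They are conditionally i.i.d.\ given a random mean, which is distributed as $\tanh(h+\sum_{i\le l}\artanh(\theta_ix_i))$.
\item[(C3)] $\nu_{k+1,l}[f]-\nu_{k,l+1}[f]=\nu_{k,l}[\cD f]$.
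\item[(C4)] $\nu[fR_S]=\nu_s^{(1)}[f\eps_S]$ for continuous $f=f(R)$.
\item[(C5)] Under $\nu$, we have $R_{12}\ge\min\{R_{13},R_{23}\}$ almost surely. For continuous $\psi$ and continuous functions $f$ of $(R_{ab})_{a<b\le n}$,
\[
n\,\nu[f\psi(R_{1,n+1})]=\nu[f]\,\nu[\psi(R_{12})]+\sum_{b=2}^n\nu[f\psi(R_{1b})].
\]
\end{enumerate}
The law $\nu_{k,l}$ describes an extra spin with $k$ edges and $l$ fields. The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:limit}
Let $s\in(0,1)$, and consider a sequence of $N$ along which all the errors \eqref{eq:GGerr} tend to zero. Along a subsequence, the law of $R$ under $\E\br\cdot_s$ converges to the law $\nu$ of a cavity structure with parameter $s$.
\end{proposition}

For the rest of this section we fix a cavity structure. Norms are taken under $\nu$, and $\rho_p\coloneqq\|Q_{12}\|_p$. Differentiating the binomial weights and using \eqref{eq:bias} and (C3), we obtain
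\begin{equation}\label{eq:deriv}
\frac{\mathrm d}{\mathrm du}\nu_u^{(r)}[f]=d_r\,\nu_u^{(r+1)}[\cD f],\qquad r=1,2,3 .
\end{equation}

\subsection{Control of the multi-overlaps}

In \eqref{eq:D}, the sum of $|\binom{-n}m|$ over the terms with $|T|=j$ is the coefficient of $z^j$ in $(\frac{1+z}{1-z})^n$. Evaluating at $z=1/3$ shows that
\begin{equation}\label{eq:coef}
\sum_{S,m:\ |T|=j}\left|\binom{-n}m\right|\le2^n3^j .
\end{equation}
Let $\vartheta_2\cD_2f$ be the part of \eqref{eq:D} with $|T|=2$. The operator $\cD_2$ is the one that appears in the cavity derivative of the SK model.

\begin{lemma}\label{lem:multi}
Let $\eta$ be small. For $p\in\{2,3,4\}$ and even $j\ge2$,
\begin{equation}\label{eq:multi}
\|Q_{[j]}\|_p\le C2^j\rho_p .
\end{equation}
If $f$ depends on $n$ replicas and $|f|\le F(R)$, then for $i\in\{1,2,3\}$ and all $k,l$,
\begin{align}
\big|\nu_{k,l}[d^i\cD^if]\big|&\le C8^n\|F\|_{i+1}\,\rho_{i+1}^i,\label{eq:D1}\\
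\big|\nu_{k,l}[d^i\cD^if-\beta^{2i}\cD_2^if]\big|&\le C\eta^28^n\|F\|_{i+1}\,\rho_{i+1}^i.\label{eq:D2}
\end{align}
\end{lemma}

\begin{proof}
For even $n$, let $f=\operatorname{sgn}(Q_{[n]})|Q_{[n]}|^{p-1}(\eps_{[n]}-q_n)$. By (C4), $\nu_s^{(1)}[f]=\|Q_{[n]}\|_p^p$. By (C2) and the fixed-point equation, $\nu_0^{(1)}[f]=0$. Integrate \eqref{eq:deriv} and use \eqref{eq:coef}, H\"older's inequality and (C1). This gives
\[
\|Q_{[n]}\|_p\le2^{n+1}\sum_{j\ge2}3^jd\vartheta_j\|Q_{[j]}\|_p .
\]
Let $\rho^*$ be the supremum of $2^{-j}\|Q_{[j]}\|_p$ over even $j$. It is finite, and by \eqref{eq:moments},
\[
\rho^*\le18\beta^2\rho_p+2\beta^2\rho^*\sum_{j\ge4}6^j\eta^{j-2}.
\]
For small $\eta$ the last term is at most $\rho^*/2$, which proves \eqref{eq:multi}.

A term with $|T|=j$ increases the number of replicas by at most $j$. By \eqref{eq:coef}, the terms of $d^i\cD^if$ whose sets have sizes $j_1,\dots,j_i$ have total coefficient at most $8^n\prod_{e\le i}12^{j_e}d\vartheta_{j_e}$. By (C1), H\"older's inequality and \eqref{eq:multi}, their contribution is at most
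\[
C8^n\|F\|_{i+1}\,\rho_{i+1}^i\prod_{e\le i}24^{j_e}d\vartheta_{j_e}.
\]
Finally, $\sum_{j\ge2}24^jd\vartheta_j\le C$ and $\sum_{j\ge4}24^jd\vartheta_j\le C\eta^2$. These bounds also justify the termwise differentiations below.
\end{proof}

We now assume that $\eta+\rho_\infty$ is small. The letter $\omega$ denotes any quantity that tends to zero as $\eta+\rho_\infty\to0$, uniformly over $\cK$, $s$, the model and the cavity structure. Put
\[
\bar Q\coloneqq\nu[Q_{12}],\qquad X_{ab}\coloneqq Q_{ab}-\bar Q,\qquad X\coloneqq X_{12}.
\]

\begin{lemma}\label{lem:mean}
We have $\bar Q=\omega\rho_2$. Consequently $\rho_p=(1+\omega)\|X\|_p$ for $p\ge2$.
\end{lemma}

\begin{proof}
Let $f=\eps_1\eps_2-q_2$. Then $\nu_s^{(1)}[f]=\bar Q$ and $\nu_0^{(1)}[f]=0$. Taylor's formula, \eqref{eq:deriv} and Lemma~\ref{lem:multi} give
\[
\bar Q=s\beta^2\nu_0^{(2)}[\cD_2f]+O(\eta^2\rho_2+\rho_3^2).
\]
Here $\cD_2f=f\,(\eps_1\eps_2Q_{12}-2\eps_1\eps_3Q_{13}-2\eps_2\eps_3Q_{23}+3\eps_3\eps_4Q_{34})$. By (C2) and Lemma~\ref{lem:clt},
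\[
\nu_0^{(2)}[\cD_2f]=\bar Q\,\E[1-4y_2^2+3y_2^4]=\bar Q\,(\kappa+o_\cK(1)).
\]
Lemma~\ref{lem:gauss}(i) gives $1-s\beta^2\kappa\ge c$. Also $\rho_3^2\le(\rho_\infty\rho_2^2)^{2/3}\le\rho_\infty\rho_2$. The claim follows.
\end{proof}

\subsection{The replicon equation to third order}

Set $a_3\coloneqq\nu[X_{12}^3]$ and $b_3\coloneqq\nu[X_{12}X_{13}X_{23}]$.

\begin{proposition}\label{prop:replicon}
We have
\begin{equation}\label{eq:replicon}
(1-s\lambda)(1+\omega)\|X\|_2^2=-s^2\beta^4\big(2w_1b_3-w_2a_3+\omega\|X\|_3^3\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $U_k\coloneqq\{5,\dots,k+4\}$, with $U_0=\varnothing$, and define
\begin{align*}
\Pi_k&\coloneqq Q_{\{1,3\}\cup U_k}-Q_{\{1,4\}\cup U_k}-Q_{\{2,3\}\cup U_k}+Q_{\{2,4\}\cup U_k},\\
f_k&\coloneqq \Pi_0\,(\eps_1-\eps_2)(\eps_3-\eps_4)\,\eps_{U_k},\qquad t_k\coloneqq\nu[\Pi_0\Pi_k].
\end{align*}
With the coefficients of Lemma~\ref{lem:eigen}, put
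\[
\Psi(u)\coloneqq\sum_k\varphi_k\,\nu_u^{(1)}[f_k],\qquad\tau\coloneqq\sum_k\varphi_kt_k .
\]
Then $\Psi(0)=0$ by (C2), and $\Psi(s)=\tau$ by (C4).

\smallskip
\emph{Step 1: the linear term.}
Under $\nu_0^{(2)}$, condition on the mean $y=y_2$ of the signs, and consider a term of $\cD f_k$. The expectation of $(\eps_1-\eps_2)\eps_{S\cap\{1,2\}}$ is $1-y^2$ if $S\cap\{1,2\}=\{1\}$, is $-(1-y^2)$ if $S\cap\{1,2\}=\{2\}$, and is zero otherwise. The same holds for the labels $3,4$. If $|S\cap U_k|=i$, the other labels contribute $y^{k-i+m}$. By exchangeability,
\[
d_1\nu_0^{(2)}[\cD f_k]=d_1\sum_{i,m}\binom ki\binom{-k-4}m\vartheta_{2+i+m}\,\E\big[(1-y^2)^2y^{k-i+m}\big]\,t_{i+m}.
\]
If we replace $t_{i+m}$ by $z^{i+m}$, the right side becomes
\[
d_1\E\big[\theta^2(1-y^2)^2(y+\theta z)^k(1+\theta zy)^{-k-4}\big],
\]
which is $\sK$ applied to the monomial $z^k$. Multiply by $\varphi_k$ and sum over $k$; all the series converge absolutely. Since $\sK\varphi=\lambda\varphi$, we obtain the exact identity $\Psi'(0)=\lambda\tau$.

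\smallskip
\emph{Step 2: Taylor's formula.}
We have $|f_k|\le4|\Pi_0|$, $\|\Pi_0\|_p\le4\rho_p$ and $\sum_{k\ge1}8^k|\varphi_k|\le C\eta$. By \eqref{eq:deriv} and Lemma~\ref{lem:multi},
\[
\Psi''(0)=\beta^4\nu_0^{(3)}[\cD_2^2f_0]+O(\eta\rho_3^3),\qquad
\sup_u|\Psi'''(u)|\le C\rho_4^4\le C\rho_\infty\rho_3^3 .
\]
The quantity $\nu_0^{(3)}[\cD_2^2f_0]$ is a finite combination of third moments of the $Q_{ab}$ with bounded coefficients. Let $I$ be the same combination with $X_{ab}$ in place of $Q_{ab}$. By Lemma~\ref{lem:mean}, the two differ by $\omega\rho_3^3$. Therefore
\begin{equation}\label{eq:taylor}
(1-s\lambda)\tau=\tfrac12s^2\beta^4\big(I+\omega\|X\|_3^3\big).
\end{equation}
Only even $k$ occur in $\tau$, so \eqref{eq:multi} gives $\tau=t_0+O(\eta\rho_2^2)$. By (C5),
\begin{equation}\label{eq:GGX}
n\,\nu[FX_{1,n+1}]=\sum_{b=2}^n\nu[FX_{1b}]
\end{equation}
for functions $F$ of the overlaps of the first $n$ replicas. In particular $\nu[X_{12}X_{13}]=\frac12\|X\|_2^2$ and $\nu[X_{12}X_{34}]=\frac13\|X\|_2^2$. Hence $t_0=\frac43\|X\|_2^2$, and
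\begin{equation}\label{eq:tau}
\tau=\tfrac43(1+\omega)\|X\|_2^2 .
\end{equation}

\smallskip
\emph{Step 3: evaluation of $I$.}
We organize this finite sum as the value at zero of a polynomial in the number of replicas, a device used in \cite{AC}. For an integer $\fn\ge8$, let
\[
\Xi\coloneqq\sum_{a<b\le\fn}\eps_a\eps_bX_{ab},\qquad\Gamma_a\coloneqq\sum_{b\le\fn,\ b\ne a}X_{ab}.
\]
Expand $\nu_0^{(3)}[f_0\Xi^2]$ one factor at a time. If $n$ labels are already in use, there are $\binom{\fn-n}m$ ways to choose $m$ new ones, and all choices give the same expectation. So $\nu_0^{(3)}[f_0\Xi^2]$ is a polynomial in $\fn$. Comparison with \eqref{eq:D} shows that its value at $\fn=0$ is $I$. We write $\equiv$ between polynomials in $\fn$ that have the same value at zero.

For any monomial $F$ in the $X_{bc}$ with $b,c\le\fn$, \eqref{eq:GGX} gives $\nu[F\Gamma_a]=\fn\,\nu[FX_{a*}]$, where $*$ is a new label. Consequently, every polynomial below that comes from terms with a factor $\Gamma_a$ is $\equiv0$.

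Let $y=y_3$ be the conditional mean of the signs under $\nu_0^{(3)}$, and put $\hat\eps_a\coloneqq\eps_a-y$. Then
\[
\Xi=\hat\Xi+\sum_a\Big(y\hat\eps_a+\frac{y^2}2\Big)\Gamma_a,\qquad\hat\Xi\coloneqq\sum_{a<b\le\fn}\hat\eps_a\hat\eps_bX_{ab}.
\]
The pair $(y,\eps)$ is independent of $R$. Also $\Pi_0$ changes sign under each of the transpositions $(1\,2)$ and $(3\,4)$. It follows that
\[
I\equiv\nu_0^{(3)}[f_0\hat\Xi^2]=4\,\nu_0^{(3)}[\Pi_0\,\hat\eps_1\hat\eps_3\hat\Xi^2].
\]
Given $y$, the $\hat\eps_a$ are independent and centered, with second moment $1-y^2$ and third moment $-2y(1-y^2)$. A term of $\hat\eps_1\hat\eps_3\hat\Xi^2$ has nonzero expectation only if its two pairs are both $\{1,3\}$, or are $\{1,c\}$ and $\{3,c\}$ in some order. Averaging over $(y,\eps)$, we get $I\equiv4\nu[\Pi_0F]$, where
\[
F\coloneqq2\tilde w_2X_{13}^2+2\tilde w_1\sum_{c\le\fn,\ c\ne1,3}X_{1c}X_{3c},\qquad
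\tilde w_1\coloneqq\E(1-y^2)^3,\quad\tilde w_2\coloneqq2\E[y^2(1-y^2)^2].
\]
The function $F$ is invariant under $(1\,3)$ and under permutations of the other labels. So $\nu[FX_{14}]=\nu[FX_{12}]=\nu[FX_{23}]$, and
\begin{align*}
0\equiv\nu[F\Gamma_1]&=\nu[FX_{13}]+(\fn-2)\,\nu[FX_{14}],\\
0\equiv\nu[F\Gamma_2]&=2\,\nu[FX_{14}]+(\fn-3)\,\nu[FX_{24}].
\end{align*}
Thus $\nu[FX_{14}]\equiv\frac12\nu[FX_{13}]$ and $\nu[FX_{24}]\equiv\frac13\nu[FX_{13}]$. Since $\Pi_0=X_{13}-X_{14}-X_{23}+X_{24}$,
\[
I\equiv\tfrac43\,\nu[FX_{13}]=\tfrac83\big(\tilde w_2a_3+(\fn-2)\tilde w_1b_3\big).
\]
Hence $I=\frac83(\tilde w_2a_3-2\tilde w_1b_3)$. By Lemma~\ref{lem:clt}, $\tilde w_i=w_i+o_\cK(1)$, and $|a_3|,|b_3|\le\|X\|_3^3$. Inserting this and \eqref{eq:tau} into \eqref{eq:taylor} proves \eqref{eq:replicon}.
\end{proof}

\section{Bounds for the overlap and the free energy}\label{sec:concl}

\subsection{The sign of the cubic term}

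\begin{lemma}\label{lem:sign}
Every cavity structure satisfies
\[
2w_1b_3-w_2a_3\ge\min\{w_2,\,w_1-w_2\}\,\|X\|_3^3 .
\]
\end{lemma}

\begin{proof}
Consider the symmetric function
\[
\psi(z,z')\coloneqq\frac{|z-z'|^3-z^3-z'^3}{12}+\frac{zz'(z+z')}4 .
\]
For $z\le z'$ it equals $z^2z'/2-z^3/6$, so that $z^2z'=\psi(z,z)+2\psi(z,z')$. By ultrametricity, the two smallest of $X_{12},X_{13},X_{23}$ are equal. Their product is therefore the sum of $\psi$ over the three pairs among them, and $b_3=3\nu[\psi(X_{12},X_{13})]$.

Let $X'$ be an independent copy of $X$. By (C5), the law of $(X_{12},X_{13})$ is the equal mixture of the laws of $(X,X)$ and $(X,X')$. Since $X$ is centered,
\begin{equation}\label{eq:b3}
b_3=\frac{a_3}2+\frac32\E\psi(X,X')=\frac{a_3}4+\frac18\E|X-X'|^3 .
\end{equation}

Next, $\E|X-X'|^3\ge2\|X\|_3^3$; compare \cite{CK}. This follows by taking expectations in
\[
|z-z'|^3\ge|z|^3+|z'|^3-3zz'(|z|+|z'|).
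\]
The two sides here are equal when $zz'\le0$. When $z\ge z'\ge0$ their difference is $6zz'^2-2z'^3\ge0$, and the other cases are symmetric. By \eqref{eq:b3},
\[
2w_1b_3-w_2a_3\ge\frac{w_1}2\|X\|_3^3+\Big(\frac{w_1}2-w_2\Big)a_3
\ge\Big(\frac{w_1}2-\Big|\frac{w_1}2-w_2\Big|\Big)\|X\|_3^3 ,
\]
which is the claim.
\end{proof}

\begin{proposition}\label{prop:rigid}
There is $\epsilon_0>0$ such that, if $(\beta,h)\in\cK$ and $\alpha\le1+\epsilon_0$, every cavity structure with $\eta+\rho_\infty\le\epsilon_0$ satisfies
\[
\rho_2\le C(s\lambda-1)_+ .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gauss}(iii) and compactness, there is $\epsilon_1\in(0,\frac12)$ such that $\min\{w_2,w_1-w_2\}\ge c$ when $|\alpha-1|\le\epsilon_1$. We take $\epsilon_0\le\epsilon_1$ small.

Suppose that $\alpha<1-\epsilon_1$ or $s\le\frac12$. Lemma~\ref{lem:eigen} gives $1-s\lambda\ge c$. Then \eqref{eq:replicon} gives
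\[
\|X\|_2^2\le C\|X\|_3^3\le2C\rho_\infty\|X\|_2^2 ,
\]
so $X=0$ if $\epsilon_0$ is small.

Otherwise $|\alpha-1|\le\epsilon_1$ and $s>\frac12$. By Lemma~\ref{lem:sign}, the right side of \eqref{eq:replicon} is at most $-c\|X\|_3^3\le-c\|X\|_2^3$. Hence $\|X\|_2\le C(s\lambda-1)_+$. In both cases Lemma~\ref{lem:mean} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:end}

\emph{Uniqueness.} Let $\pi'$ be another fixed point. Set $R_S\coloneqq\int z^{|S|}\pi'(\mathrm dz)$. Under $\nu_{k,l}$, let the signs be conditionally i.i.d.\ with mean $\tanh(h+\sum_{i\le k+l}\artanh(\theta_ix_i))$, where $k$ of the $x_i$ have law $\pi'$ and the others have law $\pi$. This is a cavity structure with $s=1$. Indeed, (C3) follows from the expansion \eqref{eq:expand} below, (C4) follows from the fixed-point equation for $\pi'$, and the other properties are immediate.

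Here $X=0$, and $\rho_\infty=o_\cK(1)$ by Lemma~\ref{lem:clt}. By Lemmas~\ref{lem:mean} and~\ref{lem:multi}, $\pi$ and $\pi'$ have the same even moments. So $\theta x$ has the same law under both, and the fixed-point equation gives $\pi'=\pi$.

\smallskip
\emph{Proof of \eqref{eq:main2}.} Let $\epsilon\le\epsilon_0/2$ be given by Proposition~\ref{prop:local} with $\delta=\epsilon_0/2$, and take $\eta_\cK\le\epsilon$ small. The sum in \eqref{eq:sumrule} lies in $[0,C]$. If $\alpha>1+\epsilon$, then $\lambda\ge1+\epsilon/2$ by Lemma~\ref{lem:eigen}, and \eqref{eq:main2} holds for a large enough $C_\cK$.

Now let $\alpha\le1+\epsilon$. Choose a sequence of $N$ that realizes the upper limit in \eqref{eq:main2}. By \eqref{eq:GGint}, we may assume that along this sequence all the errors \eqref{eq:GGerr} tend to zero for almost every $s\in(0,1)$. Fix such an $s$. By Proposition~\ref{prop:limit}, every subsequential limit of the law of $R$ comes from a cavity structure. Proposition~\ref{prop:local} shows that $\rho_\infty\le\epsilon_0/2$ for this structure. Proposition~\ref{prop:rigid} and \eqref{eq:multi} now give
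\[
\limsup_N\E\br{Q_{[j]}^2}_s\le C4^j(s\lambda-1)_+^2\qquad\text{for even }j .
\]
By \eqref{eq:sumrule} and the reverse Fatou lemma,
\[
\limsup_{N\to\infty}|\phi^{\RS}-\phi_N|\le C\sum_{j\ge2}4^jd\vartheta_j\int_0^1(s\lambda-1)_+^2\dd s\le C(\lambda-1)_+^3 .
\]

\emph{Proof of \eqref{eq:main1}.} If $\lambda\le1$, apply \eqref{eq:main2}. If $\lambda>1$, apply Theorem~\ref{thm:unstable}, which is proved next and does not use the preceding sections. \qed

\section{Proof of symmetry breaking in the unstable region}\label{sec:unstable}

In this section $d$, $J$, $h$ and the fixed point $\pi$ are arbitrary. We differentiate the one-step bound at Parisi parameter $1$, as Toninelli \cite{Toninelli} did for the SK model. A related expansion around a uniform fixed point gives the Kesten--Stigum bound in \cite{CEJKK}.

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Assume that $\limsup_N\phi_N\ge\phi^{\RS}$. We show that $\lambda\le1$.

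By \eqref{eq:y}, $\pi$ is carried by $(-1,1)$. Let $a\ge0$ be a bounded measurable function with compact support in $(-1,1)$. Let $\chi_i$ be Bernoulli variables with mean $p$ and let $\xi_i$ be uniform signs, all independent. For small $\epsilon>0$, put $\tilde x_i\coloneqq x_i+\epsilon\chi_ia(x_i)\xi_i\in(-1,1)$, and
\[
Z_{\mathrm v}\coloneqq\sum_{\eps=\pm1}e^{h\eps}\prod_{i\le D_0}(1+\theta_i\tilde x_i\eps),\qquad Z_{\mathrm e}\coloneqq1+\theta\tilde x_1\tilde x_2 .
\]
Let $\E'$ be the average over the $\xi_i$. The one-step bound (\cite{PT} for the Poisson ensemble, \cite[Section~3.2]{LO} for prescribed degrees) states that, for $0<m<1$,
\[
\limsup_{N\to\infty}\phi_N\le\mathcal P(m)\coloneqq\frac d2\E\log\cosh J+\frac1m\E\log\E'Z_{\mathrm v}^m-\frac d{2m}\E\log\E'Z_{\mathrm e}^m .
\]
Both $Z_{\mathrm v}$ and $Z_{\mathrm e}$ are affine in each $\tilde x_i$, so $\mathcal P(1)=\phi^{\RS}$. Our assumption therefore gives $\mathcal P'(1)\le0$.

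The derivative of $m^{-1}\log\E'Z^m$ at $m=1$ is the relative entropy, with respect to the uniform law, of the law of $\xi$ with density $Z/\E'Z$. It equals the sum of the relative entropies of the marginals plus a term $\mathcal I(Z)\ge0$, the relative entropy with respect to the product of the marginals.

For $Z_{\mathrm e}$, the marginal of $\xi_1$ has density proportional to $1+\theta\tilde x_1x_2$. For $Z_{\mathrm v}$, the marginal of $\xi_i$ has density proportional to $1+\theta_i\tilde x_iy$, where $y$ is computed from the other $x_j$ as in \eqref{eq:y}. By \eqref{eq:bias} and the fixed-point equation, the marginal terms cancel in expectation. Thus
\[
\E\,\mathcal I(Z_{\mathrm v})\le\frac d2\,\E\,\mathcal I(Z_{\mathrm e}).
\]
On the left, keep only the event that exactly two of the $\chi_i$ equal $1$. Divide by $p^2d/2$, let $p\downarrow0$, and use \eqref{eq:bias} twice. We obtain
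\begin{equation}\label{eq:info}
d_1\,\E\,\mathcal I\big(V(\tilde x_1,\tilde x_2)\big)\le\E\,\mathcal I(1+\theta\tilde x_1\tilde x_2),
\end{equation}
where now $\chi_1=\chi_2=1$ and
\[
V(z_1,z_2)\coloneqq\sum_{\eps=\pm1}\frac{1+y_2\eps}2(1+\theta_1z_1\eps)(1+\theta_2z_2\eps).
\]

If $Z$ is positive and affine in each of two variables, the tilted signs $\xi_1,\xi_2$ have means $O(\epsilon)$ and covariance $\epsilon^2a(x_1)a(x_2)\,\partial_1\partial_2\log Z(x_1,x_2)$. Hence
\[
\mathcal I(Z)=\tfrac12\epsilon^4a(x_1)^2a(x_2)^2\big(\partial_1\partial_2\log Z(x_1,x_2)\big)^2+O(\epsilon^5).
\]
The error is uniform for the two functions in \eqref{eq:info}, because $\eta<1$. With $\Theta(z)\coloneqq(y_2+\theta_1z)/(1+\theta_1zy_2)$, we have $V=(1+\theta_1z_1y_2)(1+\theta_2z_2\Theta(z_1))$, and so
\[
\partial_1\partial_2\log V=\frac{\theta_2\,\Theta'(z_1)}{(1+\theta_2z_2\Theta(z_1))^2},\qquad
\partial_1\partial_2\log(1+\theta z_1z_2)=\frac\theta{(1+\theta z_1z_2)^2}.
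\]
Note that $\sK\varphi=d_1\E[(\Theta')^2\varphi(\Theta)]$. For finite measures on $[-1,1]$, define $\mu\sK$ by $\int\varphi\dd(\mu\sK)=\int\sK\varphi\dd\mu$, and set
\[
\mathcal B(\mu,\mu')\coloneqq\iint\E\frac{\theta^2}{(1+\theta zz')^4}\,\mu(\mathrm dz)\,\mu'(\mathrm dz').
\]
Then $\mathcal B(\mu\sK,\mu')=d_1\iint\E(\partial_1\partial_2\log V)^2\dd\mu\dd\mu'$. The law of $V$ is symmetric in its two arguments, so
\begin{equation}\label{eq:sym}
\mathcal B(\mu\sK,\mu')=\mathcal B(\mu,\mu'\sK).
\end{equation}
Dividing \eqref{eq:info} by $\epsilon^4/2$ and letting $\epsilon\downarrow0$ gives
\begin{equation}\label{eq:form}
\mathcal B(\mu\sK,\mu)\le\mathcal B(\mu,\mu)
\end{equation}
for $\mu=a^2\pi$. By monotone convergence, \eqref{eq:form} holds for every finite measure $\mu\ll\pi$.

The law of $D_2+1$ is absolutely continuous with respect to that of $D_1$. So the law of $\Theta(x)$, with $x\sim\pi$, is absolutely continuous with respect to $\pi$. By induction, $\mu_n\coloneqq\pi\sK^n\ll\pi$ for all $n$. Put $c_n\coloneqq\mathcal B(\mu_n,\pi)\ge0$. By \eqref{eq:sym}, $\mathcal B(\mu_i,\mu_j)=c_{i+j}$. Applying \eqref{eq:form} to $\mu_n+\mu_{n+1}$ gives
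\[
c_{2n+2}+c_{2n+3}\le c_{2n}+c_{2n+1}.
\]
So $(c_n)$ is bounded. Since $c_n\ge\frac1{16}\E\theta^2\int\sK^n1\dd\pi$, we conclude that $\lambda\le1$.
\end{proof}

\appendix

\section{Finite-volume arguments}\label{app}

We use a standard consequence of Gaussian interpolation. If the covariance of a Gaussian term in a Hamiltonian changes uniformly by at most $\delta$, then $\E\log Z$ changes by at most $\delta$, and $\E\br F$ changes by at most $2n^2\|F\|_\infty\delta$ for a function $F$ of $n$ replicas.

\subsection{Proof of Lemma~\ref{lem:basic}}

(a) Since $|\log W_{k,l}|\le C(1+k+l)$, these factors contribute $O(\log N)$ in $L^1$ and can be dropped. Given the other randomness, the variance due to $g_N$ is $O(N^{3/5})$ by the Gaussian Poincar\'e inequality.

Now average over $g_N$, and attach the variables $\theta$ and $x$ to the positions of the list. The average changes by $O(1)$ when we change one of these variables, change one entry of the list, or increase $A$ or $B$ by one. For a marked entry, this holds because the covariance of $g_N$ changes by $O(N^{3/5}/M)=o_N(1)$. The Poincar\'e inequality for $A$ and $B$, together with the bounded-differences inequality for independent variables and for a uniform permutation, gives variance $O(N)$. The same argument applies to the two-replica partition function restricted to $\mathcal S$.

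(b) With probability $1-o_N(1)$, the $k$ uniform marked positions are distinct. By symmetry we may take them to be $1,\dots,k$. \emph{Unmark} these positions: define $R_S$, $g_N$ and the factors $W_{k',l'}$ using only the other $M-k$ marks. Each $R_S$ changes by $O(1/M)$, and the covariance of $g_N$ changes by $o_N(1)$. The factors $W_{k',l'}$ can be coupled to agree with probability $1-O(M^{-1}\log N)$. So $\E\br F_s$ changes by $o_N(1)$, for either choice of the $k$ positions in $F$.

After unmarking, positions $1,\dots,k$ play no role in the Gibbs measure. On the event $M+2A+B+k\le L$, they are exchangeable with the first $k$ unused positions. This proves the first claim. A product of Gibbs averages is a Gibbs average over more replicas, so the second claim follows by polynomial approximation. \qed

\subsection{Proof of Proposition~\ref{prop:limit}}

Let $\br\cdot^-$ be the Gibbs expectation of the \emph{reduced system}. It has $N-1$ vertices and $M-1$ marks, and it keeps the values of $\Lambda$ and of all the perturbation parameters. The proof of Lemma~\ref{lem:basic} applies to it without change. For a function $f$ of $n$ replicas, define
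\[
\nu^N_{k,l}[f]\coloneqq\E\,\frac{\br{\sum_{\eps_1,\dots,\eps_n}f(R,\eps)\prod_{a\le n}w_{k,l}(\sigma^a,\eps_a)}^-}{\big(\br{W_{k,l}}^-\big)^n},
\]
with a new copy of $w_{k,l}$. By a diagonal argument, we may assume that $\nu^N_{k,l}$ converges weakly to some $\nu_{k,l}$ for all $k,l$. The limits are exchangeable.

\emph{(C1).} The law of $R$ under $\nu^N_{k,l}$ is its law in the reduced system with one more factor $W_{k,l}$. The number of these factors is Poisson with a diverging mean. Adding one therefore changes the law by $o_N(1)$ in total variation.

\emph{(C2).} This holds for each $N$, because $w_{0,l}$ does not depend on $\sigma$.

\emph{(C3).} Let $\br\cdot'$ be the Gibbs expectation of $(\sigma,\eps)$ that defines $\nu^N_{k,l}$. Add a factor $1+\theta\eps\zeta$, where $\zeta$ is either the spin at a uniform marked position or an independent $x\sim\pi$. The new average of $f$ is
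\begin{equation}\label{eq:expand}
\frac{\br{f\prod_{a\le n}(1+\theta\eps_a\zeta^a)}'}{(1+\theta\br{\eps\zeta}')^n}
=\sum_{S\subset[n]}\sum_{m\ge0}\binom{-n}m\theta^{|T|}\Big\langle f\eps_T\prod_{a\in T}\zeta^a\Big\rangle' ,
\end{equation}
with $T$ as in \eqref{eq:D}. Averaging over the choice of $\zeta$ turns the product into $R_T$ in the first case and into $q_{|T|}$ in the second. Subtracting gives (C3) for each $N$. The series converges uniformly, so (C3) holds in the limit.

\emph{(C4).} We claim that, for continuous $f$,
\begin{equation}\label{eq:cavitystep}
\E\br{f\big(R,(\sigma^a_{v_1})_a\big)}_s\longrightarrow\nu_s^{(1)}[f].
\end{equation}
Unmark position $1$, at a cost of $o_N(1)$. In the regular ensemble, the other $d-1$ occurrences of the vertex $v_1$ among the first $L$ positions are placed uniformly. In the Poisson ensemble, each other position holds $v_1$ independently with probability $1/N$. In both cases, with probability $1-o_N(1)$, the vertex $v_1$ is at no other marked position and has no loop.

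Let $K$ and $K'$ be the numbers of edges and fields at $v_1$. We have $2A/(dN)\to s$ and $B/(dN)\to1-s$ in probability. Hence the conditional law of $(K,K')$ given $(A,B)$ converges, in probability and in total variation, to the law of $(K,D_1-K)$ with $K$ binomial with parameters $(D_1,s)$. Since $0<s<1$, the means of $A$ and $B$ diverge. So, up to $o_N(1)$ in total variation, $(A-K,B-K')$ is independent of $(K,K')$ and has the law of $(A,B)$.

Delete the vertex $v_1$ and its factors. The remaining list has the law of the list on $N-1$ vertices, and it is independent of the positions that were deleted. By exchangeability, we may move the $K$ former partners of $v_1$ to the first $K$ unused positions. Up to $o_N(1)$ in total variation, the original system is thus the reduced system with one extra spin, which has $K'$ fields and is joined to the first $K$ unused positions. By Lemma~\ref{lem:basic}(b), we may join it to independent uniform marked positions instead; the normalizing denominator is bounded below for fixed $(K,K')$. This proves \eqref{eq:cavitystep}.

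By \eqref{eq:cavitystep} and (C1), the law of $R$ under $\E\br\cdot_s$ converges to $\nu$. Symmetry among the marks gives
\[
\E\br{f(R)R_S}_s=\E\Big\langle f(R)\prod_{a\in S}\sigma^a_{v_1}\Big\rangle_s,
\]
and (C4) follows from \eqref{eq:cavitystep}.

\emph{(C5).} The identities are the limits of \eqref{eq:GGerr}, extended from polynomials to continuous functions. They are the Ghirlanda--Guerra identities \cite{GG}. With $R_{aa}\coloneqq1$, the array $(R_{ab})$ is exchangeable and positive semidefinite. Panchenko's theorem \cite{PanUltra} states that such an array is ultrametric when it satisfies these identities. \qed

\end{document}
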